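\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Aa}{\boldsymbol a}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ds}{\mathsf D}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[The Bourgain--Spencer conjecture for the $\nabla\phi$ model]{The Bourgain--Spencer conjecture\\ for the Helffer--Sj\"ostrand equation}
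\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bourgain discovered that the averaged Green's function of a weakly random elliptic operator with iid coefficients is the inverse of a surprisingly local operator. We prove the corresponding statement, with no smallness assumption, for the Helffer--Sj\"ostrand equation of the $\nabla\phi$ model with a smooth uniformly convex potential. Here the averaged Green's function is the covariance of the field. In every dimension $d\ge2$, the effective coefficient kernel is $O(|x|^{-3d})$ at zero tilt and $O(|x|^{-2d})$ at other tilts. We compute its tail in terms of the surface tension and determine exactly when these exponents are attained. We also obtain large-distance expansions to all orders for the covariance and for all cumulants of the field.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, and let $V\in C^\infty(\R)$ be an even potential such that, for some $\lambda>0$,
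\begin{equation}\label{eq:V}
\lambda\le V''\le\tfrac1\lambda,\qquad \sup|V^{(n)}|<\infty\quad\text{for all $n\ge3$}.
\end{equation}
We write $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$, and $\nabla^*$ for the adjoint of $\nabla$. Given a tilt $u\in\R^d$, let $\mu_{N,u}$ be the law of $\eta=u+\nabla\phi$, where $\phi$ is a function of zero sum on $\Lambda_N=(\Z/N\Z)^d$ with density $Z_N(u)^{-1}\exp(-\sum_{x,i}V(\eta_i(x)))$. This is the $\nabla\phi$ model, or anharmonic crystal. By the work of Funaki and Spohn~\cite{FS}, $\mu_{N,u}$ converges weakly to the unique tempered ergodic gradient Gibbs measure $\mu_u$ of tilt $u$, and $\sigma_N(u):=-N^{-d}\log(Z_N(u)/Z_N(0))$ converges to the surface tension~$\sigma(u)$.

The covariance $\Cc(x):=\Cov_{\mu_u}(\eta(x);\eta(0))$ is an averaged solution operator in the sense of stochastic homogenization. Indeed, let $\eta_t$ be the stationary Langevin dynamics of $\mu_u$, and for deterministic $f\in\ell^2(\Z^d)^d$ consider the Helffer--Sj\"ostrand equation in its parabolic form,
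\begin{equation}\label{eq:HS}
(\partial_t+\nabla^*\Aa\nabla)w_f=\nabla^*f,\qquad \Aa(t,x)=\operatorname{diag}\big(V''(\eta_{t,i}(x))\big)_{1\le i\le d}.
\end{equation}
Its time-stationary gradient solution satisfies $\E[\nabla w_f]=\Cc*f$, cf.~\cite{HS,NS,GOS}. As in~\cite[Lemma~1.1]{DGL}, the average thus solves a deterministic equation $B\,\E[w_f]=\nabla^*f$. The symbol of the convolution operator $B$ is determined by
\begin{equation}\label{eq:B}
\Cc(x)=\int_{\T^d}e^{ix\cdot\xi}\,\frac{g(\xi)\otimes\bar g(\xi)}{\hat B(\xi)}\,\frac{d\xi}{(2\pi)^d},\qquad g_j(\xi):=e^{i\xi_j}-1,
\end{equation}
where $\T^d=\R^d/2\pi\Z^d$. We take~\eqref{eq:B} as the definition of $B$, and we ask how close $B$ is to a local operator.

For static iid coefficients of small contrast $\delta$, Bourgain~\cite{Bou} and Kim and Lemm~\cite{KL} showed that $B=\nabla^*B_0\nabla$ with $|B_0(x)|\lesssim|x|^{-3d+C\delta}$; see~\cite{DLP} for extensions. Duerinckx, Gloria and Lemm~\cite{DGL} observed that averages then homogenize to four times the order allowed by corrector theory. They formulated the Bourgain--Spencer conjecture: $\hat B_0$ should have $2d-$ derivatives at arbitrary contrast, under suitable mixing conditions. Bhagwati and Lemm~\cite{BhL} recently obtained the sharp decay $|x|^{-3d}$, still for iid coefficients of small contrast. At arbitrary contrast, Duerinckx~\cite{Due} reached the order $d-$ for Gaussian coefficients with integrable correlations. For static coefficients that are functions of a massless field, Conlon and Dabkowski~\cite{CD} obtained a small positive order.

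The field $\Aa$ in~\eqref{eq:HS} has arbitrary contrast, and it is built from a non-Gaussian field with non-summable correlations. Naddaf and Spencer~\cite{NS} homogenized it to prove the central limit theorem for $\eta$, and Delmotte and Deuschel~\cite{DD} proved $|\Cc(x)|\lesssim|x|^{-d}$. Quantitative homogenization has since given small algebraic rates of convergence and the $C^{2,\alpha}$ regularity of $\sigma$, cf.~\cite{AW,Wu,AD}. Conlon and Spencer~\cite{CS} controlled third cumulants under a restriction on the contrast. Renormalization group methods apply to small perturbations of the Gaussian model~\cite{GK,BY,AKM,Hil}.

Our main result describes $B$ to all orders for every potential satisfying~\eqref{eq:V}. Set
\[\kappa:=3\ \text{ if $u=0$},\qquad\kappa:=2\ \text{ if $u\ne0$},\qquad\nu:=(\kappa-1)d.\]
An exponent $M\pm$ stands for $M\pm\delta$ with $\delta>0$ arbitrary. A function on $\R^d\setminus\{0\}$ is \emph{log-homogeneous of degree $j$} if it is a polynomial in $\log|\xi|$ whose coefficients are smooth and homogeneous of degree $j$.

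\begin{theor}\label{th:main}
Let $d\ge2$ and assume~\eqref{eq:V}. Then $\sigma$ is smooth, and for every $u\in\R^d$ we can write $B=\nabla^*B_0\nabla$ for a self-adjoint convolution operator $B_0$ with $\hat B_0(0)=\bar\Aa:=D^2\sigma(u)$ and with the following properties.
\begin{enumerate}[(i)]
\item \emph{Regularity.} The symbol $\hat B_0$ belongs to $C^{\nu-1}(\T^d)$, and its derivatives of order $\nu-1$ are log-Lipschitz. In particular, at zero tilt it has the Bourgain--Spencer regularity $C^{2d-}$.
\item \emph{Complete expansion.} The symbol $\hat B_0$ is smooth on $\T^d\setminus\{0\}$. There are log-homogeneous functions $H_j$ of degree $j\ge0$ such that, for all $M$ and $i$,
\begin{equation}\label{eq:exp}
\partial^i\Big(\hat B_0-\sum_{j<M}H_j\Big)(\xi)=O(|\xi|^{M-i-})\qquad\text{as $\xi\to0$}.
\end{equation}
\item \emph{Kernel asymptotics.} Let $\bar\Cc:=-\partial^2\bar G$, where $\bar G$ is the fundamental solution of $-\operatorname{div}\bar\Aa\partial$ on $\R^d$. Then $B_0(x)=-\Sigma(x)+O(|x|^{-\kappa d-1+})$, where $\Sigma$ is homogeneous of degree $-\kappa d$ and is given by
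\begin{equation}\label{eq:Sigma}
\Sigma_{ij}:=\frac1{\kappa!}\,\partial_{ii_1\ldots i_\kappa}\sigma(u)\,\partial_{jj_1\ldots j_\kappa}\sigma(u)\,\bar\Cc_{i_1j_1}\cdots\bar\Cc_{i_\kappa j_\kappa}.
\end{equation}
\item \emph{Optimality.} We have $B(x)=\partial_i\partial_j\Sigma_{ij}(x)+O(|x|^{-\kappa d-3+})$, and $\partial_i\partial_j\Sigma_{ij}$ vanishes identically on $\R^d\setminus\{0\}$ if and only if $D^{\kappa+1}\sigma(u)=0$. If $D^{\kappa+1}\sigma(u)\ne0$, no factorization $B=\nabla^*B_0\nabla$ has a symbol $\hat B_0$ of class $C^\nu$ near the origin.
\end{enumerate}
\end{theor}

Thus the conjectured exponent holds at zero tilt, while it drops from $2d$ to $d$ at every tilt where $D^3\sigma\neq0$. Both exponents are attained, cf.\ Remark~\ref{rem:ex}. The following consequences extend the Naddaf--Spencer theorem to all orders, in the form predicted by Symanzik's theory of lattice corrections~\cite{Sym}.

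\begin{cor}\label{cor:main}
Under the same assumptions, the following hold.
\begin{enumerate}[(a)]
\item Let $\Cc^{\rm loc}$ be obtained from~\eqref{eq:B} by replacing $\hat B_0$ near the origin by its Taylor polynomial of degree $\nu-1$. If $\e$ is small and $\hat f$ is supported in $\{|\xi|\le\e\}$, then
\[\|\Cc*f-\Cc^{\rm loc}*f\|_{\ell^2}\lesssim\e^\nu|\!\log\e|\,\|f\|_{\ell^2}.\]
\item There are log-homogeneous functions $Y_j$ of degree $-d-j$, with no logarithm for $j<\nu$, such that for all $M\ge1$,
\[\Cc(x)=\bar\Cc(x)+\sum_{1\le j<M}Y_j(x)+O(|x|^{-d-M+}).\]
\item Let $f:\R^d\to\R^d$ satisfy $\hat f\in C^\infty_c$, and let $n\ge2$. There are polynomials $\pi_j$ such that, for all $M$, the $n$th cumulant of $\e^{d/2}\sum_xf(\e x)\cdot\eta(x)$ under $\mu_u$ equals
\[\e^{(n-2)d/2}\Big(\sum_{0\le j<M}\e^j\pi_j(\log\e)+O(\e^{M-})\Big).\]
\end{enumerate}
\end{cor}

The proof uses neither Bourgain's series nor any homogenization result. We give a mass $m$ to the low frequencies, and we view $\hat B_0$ as the massless limit of the first member of a hierarchy of vertex functions $(\Gamma^n_m)_{n\ge2}$. The De Giorgi--Nash theorem gives the crude bound $|\Gamma^n_m|\lesssim m^{-\beta(n-2)}$ for some $\beta<1$. An exact flow equation expresses $m\partial_m\Gamma^n_m$ through vertex functions with two more arguments, and it carries a factor $m^d$. Since $2\beta<d$, each use of this equation improves the crude bound, and all the $\Gamma^n_m$ are in fact bounded. This takes the place of the missing small parameter.

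The flow equation is Wetterich's~\cite{Wet}, and inductive estimates on such hierarchies go back to Polchinski~\cite{Pol} in formal perturbation theory. Nash's estimate was applied to this model in~\cite{NS,GOS,DD}, and couplings of Langevin dynamics in~\cite{FS,AD}. The conjugated operators of Section~\ref{sec:apriori} come from Conlon and Naddaf~\cite{CN}. What is new is that these tools together close the hierarchy non-perturbatively. The argument uses the Gibbs structure and the smoothness of $V$; we make no claim on static iid coefficients.

Throughout, repeated indices are summed, $e_p(x):=e^{ip\cdot x}$, and $|\xi|$ is the distance to $0$ for $\xi\in\T^d$. Implicit constants may depend on $d$, on the bounds in~\eqref{eq:V}, and on integer indices such as $n,j,M$, but never on $N$, $m$ or $u$.

\section{The effective action and its flow}

Fix a radial function $\chi\in C^\infty_c(\{|q|<2\};[0,1])$ with $\chi=1$ on the unit ball, and set $\rho_m(q):=m^2\chi(q/m)$. For $0<m\le1$, let $R=R_m$ be the convolution operator with symbol $\rho_m$ on $[-\pi,\pi)^d$. Then, for all $M$,
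\begin{equation}\label{eq:R}
\rho_m+|g|^2\simeq m^2+|\xi|^2,\qquad|R(x)|\lesssim m^{d+2}(1+m|x|)^{-M}.
\end{equation}
A dot denotes the derivative $m\partial_m$. For $A:\Lambda_N\to\R^d$ and $h:\Lambda_N\to\R$, let
\[\Psi(A,h):=\log\int_{\R^{\Lambda_N}}\exp\Big(-\sum_{x,i}V\big(u_i+A_i(x)+\nabla_i\phi(x)\big)-\tfrac12(\phi,R\phi)+(h,\phi)\Big)d\phi.\]
The Hessian $D^2_h\Psi$ is the covariance of $\phi$ under the associated probability measure, and
\begin{equation}\label{eq:BL}
(R+\tfrac1\lambda\nabla^*\nabla)^{-1}\le D^2_h\Psi\le(R+\lambda\nabla^*\nabla)^{-1}.
\end{equation}
The upper bound is the Brascamp--Lieb inequality~\cite{BL}, and the lower bound follows from an integration by parts and the Cauchy--Schwarz inequality. Hence $\Psi(A,\cdot)$ has a unique minimizer $h(A)$, which is smooth in $A$. Let $\langle\cdot\rangle_A$ be the expectation associated with $(A,h(A))$, so that $\langle\phi\rangle_A=0$. If $A$ is constant, then $h(A)=0$, by translation invariance and because the zero mode of $\phi$ decouples. The \emph{effective action} is
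\[\Gamma(A):=-\Psi(A,h(A)).\]

\begin{lem}\label{lem:flow}
With $V'$ acting componentwise,
\begin{gather}
D\Gamma(A)=\langle V'(u+A+\nabla\phi)\rangle_A,\qquad\langle\phi\otimes\phi\rangle_A=\big(R+\nabla^*D^2\Gamma(A)\nabla\big)^{-1},\label{eq:DG}\\
\dot\Gamma(A)=\tfrac12\operatorname{Tr}\Big[\dot R\,\big(R+\nabla^*D^2\Gamma(A)\nabla\big)^{-1}\Big].\label{eq:Wet}
\end{gather}
\end{lem}

\begin{proof}
Since $h(A)$ is a critical point, we may keep it fixed when differentiating $\Gamma$ once. This gives the first identity, and also $\dot\Gamma(A)=\frac12\langle(\phi,\dot R\phi)\rangle_A$. A translation of the integration variable gives $\Psi(A+\nabla\psi,h-R\psi)=\Psi(A,h)-(h,\psi)+\frac12(\psi,R\psi)$, whence
\begin{equation}\label{eq:Leg}
\Gamma(A+\nabla\psi)+\tfrac12(\psi,R\psi)=\sup_h\big((h,\psi)-\Psi(A,h)\big).
\end{equation}
Conjugate convex functions have inverse Hessians. At $\psi=0$ this is the second identity, and~\eqref{eq:Wet} follows.
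\end{proof}

Let $\Lambda_N^*=(\frac{2\pi}N\Z/2\pi\Z)^d$. For $n\ge2$ and momenta $p_1,\ldots,p_n\in\Lambda_N^*$ of zero sum, the \emph{vertex function} $\Gamma^n_{N,m}(p)$ is the multilinear form on $(\mathbb C^d)^n$ given by
\[\Gamma^n_{N,m}(p)[v_1,\ldots,v_n]:=N^{-d}D^n\Gamma(0)[e_{p_1}v_1,\ldots,e_{p_n}v_n].\]
It is symmetric in the pairs $(p_i,v_i)$. By translation invariance, the right-hand side vanishes when the sum of the momenta is not zero. For $I\subset\{1,\ldots,n\}$, set $p_I=\sum_{i\in I}p_i$ and define the matrix $\Gamma_I(k)$ by
\[v'\cdot\Gamma_I(k)v:=\Gamma^{|I|+2}_{N,m}\big((p_i)_{i\in I},k,-k-p_I\big)\big[(v_i)_{i\in I},v,v'\big].\]
The Hermitian matrix $K_m:=\Gamma_\varnothing$ is the symbol of $D^2\Gamma(0)$. By~\eqref{eq:BL} and~\eqref{eq:DG},
\begin{equation}\label{eq:ell}
\lambda|g|^2\le\bar g\cdot K_mg\le\tfrac1\lambda|g|^2.
\end{equation}
Set
\begin{equation}\label{eq:PQ}
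b_m:=\rho_m+\bar g\cdot K_mg,\qquad P_m:=\frac{g\otimes\bar g}{b_m},\qquad Q_m:=\frac{\dot\rho_m}{b_m}P_m.
\end{equation}
Then $P_m$ is the symbol of the covariance of $\nabla\phi$. Moreover $|P_m|+|Q_m|\lesssim1$, and $Q_m$ is supported in $\{|k|\le2m\}$.

We now expand the inverse in~\eqref{eq:Wet} in powers of $D^2\Gamma(A)-D^2\Gamma(0)$, differentiate $n$ times at $A=0$, and compute the trace in the Fourier basis. This yields the hierarchy
\begin{equation}\label{eq:flow}
\dot\Gamma^n_{N,m}(p)[v]=\frac12\sum_{(I_1,\ldots,I_l)}(-1)^l\int_k\tr\Big[Q_m(k)\,\Gamma_{I_l}(k_l)P_m(k_l)\cdots\Gamma_{I_2}(k_2)P_m(k_2)\,\Gamma_{I_1}(k)\Big].
\end{equation}
The sum runs over ordered partitions of $\{1,\ldots,n\}$ into $l\ge1$ nonempty sets, $k_j=k+p_{I_1}+\ldots+p_{I_{j-1}}$, and $\int_k=N^{-d}\sum_{k\in\Lambda_N^*}$. Note that
\begin{equation}\label{eq:gain}
\int_k|Q_m(k)|\lesssim m^d\qquad\text{for $\tfrac1N\le m\le1$}.
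\end{equation}
At $m=\frac1N$, the operator $R$ acts on the zero mode only. Hence $u+\nabla\phi$ then has law $\mu_{N,u}$ under $\langle\cdot\rangle_0$, and
\begin{equation}\label{eq:end}
\Gamma^n_{N,1/N}(0)=D^n\sigma_N(u).
\end{equation}

\section{A priori estimates}\label{sec:apriori}

The aim of this section is the following crude bound. It is essential that $\beta<1$ and that $\beta$ does not depend on $n$.

\begin{prop}\label{prop:apriori}
There is $\beta=\beta(d,\lambda)\in(0,1)$ such that each $\Gamma^n_{N,m}$ extends to a smooth function on $\{p\in(\T^d)^n:\sum_ip_i=0\}$ with
\[|\partial_p^j\Gamma^n_{N,m}|\lesssim m^{-j-\beta(n-2)}\qquad\text{for all $n\ge2$, $j\ge0$, $0<m\le1$}.\]
\end{prop}

We work in a Morrey algebra. Let $U_r(t,x):=(t-r^2,t]\times\{y\in\Z^d:|y-x|_\infty\le r\}$, and for a function $F$ on $\R\times\Z^d$ set
\[[F]_r:=\sup_{z}\Big(\fint_{U_r(z)}|F|^2\Big)^\frac12,\qquad\|F\|:=\sup|F|+\sup_{1\le r\le1/m}r^\beta[F]_r.\]
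This norm is translation invariant and depends only on $|F|$. It satisfies
\begin{equation}\label{eq:alg}
\|FG\|\le(\sup|F|)\|G\|\le\|F\|\|G\|,\qquad\|1\|\le2m^{-\beta}.
\end{equation}
The next lemma is deterministic and fixes the value of $\beta$. It is derived from the De Giorgi--Nash theorem in Appendix~\ref{app}.

\begin{lem}\label{lem:Morrey}
There is $\beta=\beta(d,\lambda)\in(0,1)$ with the following property. Let $\Aa(t,x)$ be measurable and diagonal with $\lambda\le\Aa\le\frac1\lambda$, and let $0<m\le1$. Then every bounded solution of $(\partial_t+R+\nabla^*\Aa\nabla)w=\nabla^*f+mf'$ on $\R\times\Z^d$ satisfies
\[\|\nabla w\|+m\|w\|\lesssim\|f\|+\|f'\|.\]
\end{lem}

Fix $N$ and $m$, and let $(W_t(x))_{x\in\Lambda_N}$ be independent two-sided Brownian motions. The finite-dimensional equation
\begin{equation}\label{eq:Lang}
d\phi^A_t=\big(h(A)-R\phi^A_t-\nabla^*V'(u+A+\nabla\phi^A_t)\big)dt+\sqrt2\,dW_t
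\end{equation}
has a Lipschitz and strongly dissipative drift. It therefore has a unique time-stationary solution. This solution is a function of the Brownian increments, and its law at each time is $\langle\cdot\rangle_A$. In this section, $\eta:=u+\nabla\phi^0$ and $\Aa:=\operatorname{diag}V''(\eta)$. The difference $\psi=\phi^A-\phi^0$ is the unique bounded solution of the pathwise equation
\[(\partial_t+R)\psi+\nabla^*\big(V'(\eta+A+\nabla\psi)-V'(\eta)\big)=h(A).\]
By~\eqref{eq:V} and the implicit function theorem in $C^1_b(\R;\R^{\Lambda_N})$, it is smooth in $A$, with deterministic bounds on all derivatives. So we may differentiate in $A$ under expectations.

Let $\Sc$ be the space of bounded, time-continuous, complex random fields on $\R\times\Lambda_N$ that are functions of the Brownian increments commuting with space-time shifts. We extend them periodically to $\Z^d$, and we write $\|F\|$ for the essential supremum of the above norm. For $F\in\Sc$, the expectation $\E F$ is a constant, and averaging over $U_{1/m}$ gives
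\begin{equation}\label{eq:mean}
|\E F|\le m^\beta\|F\|.
\end{equation}
For any $p\in\T^d$, the operators
\[\nabla_p:=e_{-p}\nabla e_p,\quad R_p:=e_{-p}Re_p,\quad\Ds_p:=(\nabla_p,m),\quad\Lc_p:=\partial_t+R_p+\nabla_p^*\Aa\nabla_p\]
preserve periodicity. By~\eqref{eq:R}, we have $R_p+\nabla_p^*\Aa\nabla_p\gtrsim\Ds_p^*\Ds_p\ge m^2$ as Hermitian matrices on $\mathbb C^{\Lambda_N}$. Hence $\Lc_p^{-1}$ is well-defined on $\Sc$ and smooth in $p$. We need to solve under the constraint of zero expectation.

\begin{lem}\label{lem:proj}
For $p\in\T^d$, $f\in\Sc^d$ and $f'\in\Sc$, there is a unique pair $(w,c)\in\Sc\times\mathbb C$ with
\[\Lc_pw=\nabla_p^*f+mf'+c,\qquad\E w=0.\]
It depends smoothly on $p$, and $\|\Ds_pw\|\lesssim\|f\|+\|f'\|$.
\end{lem}

\begin{proof}
Normalize $\|f\|+\|f'\|=1$, and set $\ell^2=m^2+|g(p)|^2$. Let $w_0=\Lc_p^{-1}(\nabla_p^*f+mf')$ and $z=\Lc_p^{-1}1$. We apply Lemma~\ref{lem:Morrey} to $e_pw_0$ and $e_pz$, writing $1=\ell^{-2}(\nabla_p^*g(p)+m^2)$. This gives
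\[\|\Ds_pw_0\|\lesssim1,\qquad\|\Ds_pz\|\lesssim m^{-\beta}\ell^{-1}.\]
By~\eqref{eq:mean}, $\ell|\E w_0|=|\E\Ds_pw_0|\lesssim m^\beta$. Testing the equation for $z$ with $\bar z$ and using stationarity, we get $\operatorname{Re}\E z\gtrsim\E|\Ds_pz|^2$. Taking instead the expectation of that equation, we get
\[1=\rho_m(p)\E z+\bar g(p)\cdot\E[\Aa\nabla_pz]\lesssim\ell\,(\E|\Ds_pz|^2)^\frac12.\]
Hence $|\E z|\gtrsim\ell^{-2}$. The solution is necessarily $w=w_0+cz$ with $c=-\E w_0/\E z$, and the bound $|c|\lesssim\ell m^\beta$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
We first construct the extension and then estimate it.

\step1 Representation formula.

\noindent
Let $p_1,\ldots,p_{n-1}\in\T^d$ and let $v_1,\ldots,v_n$ be unit vectors. For nonempty $I\subset\{1,\ldots,n-1\}$, we define $(w_I,c_I)\in\Sc\times\mathbb C$ by induction on $|I|$ through
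\begin{gather}
(\partial_t+R_{p_I})w_I+\nabla_{p_I}^*J_I=c_I,\qquad\E w_I=0,\label{eq:wI}\\
J_I:=\sum_{\pi}V^{(1+|\pi|)}(\eta)\prod_{I'\in\pi}E_{I'}.\nonumber
\end{gather}
Here $\pi$ runs over the partitions of $I$, products are componentwise, $E_{\{i\}}:=v_i+\nabla_{p_i}w_{\{i\}}$, and $E_I:=\nabla_{p_I}w_I$ for $|I|\ge2$. The unknown $w_I$ enters $J_I$ only through the term $\Aa\nabla_{p_I}w_I$, so Lemma~\ref{lem:proj} applies.

Suppose that the $p_i$ lie in $\Lambda_N^*$. Let $D_I$ be the derivative at $A=0$ in the directions $(e_{p_i}v_i)_{i\in I}$, extended by complex multilinearity. By translation covariance, $D_Ih$ is a multiple of $e_{p_I}$, and $e_{-p_I}D_I\phi^A$ belongs to $\Sc$. The latter field has zero expectation, since $\E\phi^A=0$ for all $A$. Differentiating~\eqref{eq:Lang} and using uniqueness, we find $D_I\phi^A=e_{p_I}w_I$. The first identity in~\eqref{eq:DG} then gives
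\begin{equation}\label{eq:rep}
\Gamma^n_{N,m}(p)[v]=v_n\cdot\E J_{\{1,\ldots,n-1\}}.
\end{equation}
We use this formula to define the extension to all $p$.

\step2 Estimates.

\noindent
We claim that
\[\|\Ds_{p_I}\partial_p^jw_I\|+\|\partial_p^jE_I\|+\|\partial_p^jJ_I\|\lesssim m^{-j-\beta|I|}.\]
We argue by induction on $|I|$, and for fixed $I$ by induction on $j$. By~\eqref{eq:alg} and the induction hypothesis, $J_I-\Aa\nabla_{p_I}w_I$ and its derivatives satisfy the required bound. For $j=0$ the claim thus follows from Lemma~\ref{lem:proj}. For $i\ge1$, the operators $\partial_p^i\nabla_p$ and $\partial_p^i\nabla_p^*$ are bounded for $\|\cdot\|$, so their norm is $O(m^{1-i})$. By~\eqref{eq:R}, $\partial_p^iR_p$ has norm $O(m^{2-i})$. Differentiating~\eqref{eq:wI} $j$ times, we therefore find that $\partial_p^jw_I$ solves the problem of Lemma~\ref{lem:proj} with $\|f\|+\|f'\|\lesssim m^{-j-\beta|I|}$. The claim follows. We insert it into~\eqref{eq:rep} and gain a factor $m^\beta$ from~\eqref{eq:mean}.
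\end{proof}

\section{Regularity of $\hat B_0$}

The flow equation removes the loss in Proposition~\ref{prop:apriori}, by the following elementary argument.

\begin{lem}\label{lem:boot}
Let $M_n:[m_0,1]\to[0,\infty)$, $n\ge3$, satisfy $M_n(m)\le C_nm^{-\beta(n-2)}$ and
\[M_n(m)\le C_n+C_n\int_m^1\tau^d\sum_{l\ge1}\sum_{\substack{n_1+\ldots+n_l=n\\n_i\ge1}}\ \prod_{i=1}^lM_{n_i+2}(\tau)\,\frac{d\tau}\tau.\]
Then each $M_n$ is bounded by a constant independent of $m_0>0$.
\end{lem}

\begin{proof}
Suppose that, for some $s\ge0$, we have $M_n(m)\lesssim1+m^{s-\beta(n-2)}$ for all $n\ge3$. This is true for $s=0$. Each product in the integral is then $\lesssim1+\tau^{s-\beta n}$. Set $\delta=1-\beta>0$. As $d\ge2=2\delta+2\beta$, we have for $m\le\tau\le1$,
\[\tau^{d+s-\beta n}\le\tau^\delta\tau^{s+\delta-\beta(n-2)}\le\tau^\delta\big(1+m^{s+\delta-\beta(n-2)}\big).\]
So the assumed bound holds with $s$ replaced by $s+\delta$. For a given $n$, we iterate until $s\ge\beta(n-2)$.
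\end{proof}

\begin{prop}\label{prop:unif}
There are continuous functions $\Gamma^n_m(p)$ of $m\in[0,1]$ and $p$, with the following properties.
\begin{enumerate}[(i)]
\item For $m>0$, they are smooth in $p$ and satisfy~\eqref{eq:ell}--\eqref{eq:flow} with $\int_k=(2\pi)^{-d}\int dk$. Moreover, for all $j\ge0$,
\begin{equation}\label{eq:unif}
|\partial^j\Gamma^n_m|\lesssim m^{-j},\qquad|\partial^j\dot\Gamma^n_m|\lesssim m^{d-j}.
\end{equation}
\item Along a subsequence $N\to\infty$, we have $\max_p|\Gamma^n_{N,1/N}(p)-\Gamma^n_0(p)|\to0$, where the maximum is over momenta in $\Lambda_N^*$.
\item The function $\sigma$ is smooth, $\Gamma^n_0(0)=D^n\sigma(u)$, and~\eqref{eq:B} holds with $\hat B=\bar g\cdot K_0g$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Lemma~\ref{lem:boot} twice, first in finite and then in infinite volume.

\step1 Infinite-volume limit.

\noindent
Let $M_n(m)$ be the maximum of $|\Gamma^n_{N,m}|$ over momenta in $\Lambda_N^*$. By Proposition~\ref{prop:apriori}, \eqref{eq:flow} and~\eqref{eq:gain}, Lemma~\ref{lem:boot} applies with $m_0=\frac1N$. Using~\eqref{eq:flow} once more, we get for such momenta
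\begin{equation}\label{eq:unifN}
|\Gamma^n_{N,m}|\lesssim1,\qquad|\dot\Gamma^n_{N,m}|\lesssim m^d,\qquad\text{for $n\ge2$, $\tfrac1N\le m\le1$}.
\end{equation}
The extended functions are Lipschitz in $p$, uniformly in $N$ and locally uniformly in $m>0$. By the Arzel\`a--Ascoli argument, along a subsequence, all the $\Gamma^n_{N,m}$ converge to limits $\Gamma^n_m$, uniformly in $p$ and locally uniformly in $m\in(0,1]$. The limits inherit the symmetry, the bounds of Proposition~\ref{prop:apriori}, \eqref{eq:ell} and~\eqref{eq:unifN}. They also inherit~\eqref{eq:flow}: in its integrated form, the Riemann sums converge. By~\eqref{eq:unifN}, $\Gamma^n_m$ has a uniform limit $\Gamma^n_0$ as $m\downarrow0$, and
\[|\Gamma^n_{N,1/N}-\Gamma^n_0|\le Cm^d+|\Gamma^n_{N,m}-\Gamma^n_m|\]
for $m\ge\frac1N$ and momenta in $\Lambda_N^*$. This proves~(ii).

By~\eqref{eq:end} and~\eqref{eq:unifN}, all derivatives of $\sigma_N$ of order $n\ge2$ are bounded uniformly in $u$ and $N$. Hence $\sigma_N\to\sigma$ in $C^\infty$ on compact sets, and $\Gamma_0^n(0)=D^n\sigma(u)$. By the Brascamp--Lieb moment inequality~\cite{BL}, all moments of $\eta(x)-u$ under $\mu_{N,u}$ are bounded uniformly in $N$, so the covariances converge to $\Cc$. Their symbols are the functions $P_{1/N}$ on $\Lambda_N^*$. Thus~(ii) and~\eqref{eq:ell} give~\eqref{eq:B}, and~(iii) is proved.

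\step2 Derivatives.

\noindent
Proposition~\ref{prop:apriori} has no loss for $n=2$: it reads $|\partial^jK_m|\lesssim m^{-j}$. Hence $|\partial^jb_m|\lesssim m^{-j}(m^2+|\xi|^2)$ and $|\partial^jP_m|\lesssim m^{-j}$. Fix $j$, and let $M_n(m):=\max_{i\le j}m^i\sup|\partial^i\Gamma^n_m|$. By Leibniz' rule in~\eqref{eq:flow}, $m^i|\partial^i\dot\Gamma^n_m|$ is bounded for $i\le j$ by $Cm^d$ times the sum of products in Lemma~\ref{lem:boot}. That lemma gives $M_n\lesssim1$, and~\eqref{eq:unif} follows.
\end{proof}

From now on we work in infinite volume, and we set $\hat B_0:=K_0$. By~\eqref{eq:ell}, $\bar\Aa=K_0(0)$ satisfies $\lambda\le\bar\Aa\le\frac1\lambda$. Integrating the second bound in~\eqref{eq:unif} improves the first one to
\begin{equation}\label{eq:impr}
|\partial^j\Gamma^n_m|\lesssim1+\int_m^1\tau^{d-j}\,\frac{d\tau}\tau.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
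We claim that
\begin{equation}\label{eq:Kdot}
|\partial^j\dot K_m|\lesssim m\quad\text{for $j\le\nu-1$},\qquad|\partial^j\dot K_m|\lesssim m^{\nu-j}\quad\text{for $j\ge\nu-1$}.
\end{equation}
For $u\ne0$, this is contained in~\eqref{eq:unif}. For $u=0$, we have $\Gamma(-A)=\Gamma(A)$, so the odd vertex functions vanish. For $n=2$, the hierarchy~\eqref{eq:flow} then reduces to the single term
\begin{equation}\label{eq:tad}
\dot\Gamma^2_m(p)[v]=-\frac12\int_k\tr\big[Q_m(k)\Gamma_{\{1,2\}}(k)\big].
\end{equation}
Hence $|\partial^j\dot K_m|\lesssim m^d\sup|\partial^j\Gamma^4_m|$, and~\eqref{eq:Kdot} follows from~\eqref{eq:impr} because $2d-1>d$.

Since $K_0=K_1-\int_0^1\dot K_m\frac{dm}m$, we conclude that $K_0\in C^{\nu-1}$ and that, for $r=|\xi-\xi'|\le\frac12$,
\[|\partial^{\nu-1}K_0(\xi)-\partial^{\nu-1}K_0(\xi')|\lesssim r+\int_0^1\min(m,r)\,\frac{dm}m\lesssim r|\!\log r|.\qedhere\]
\end{proof}

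\section{Expansions to all orders}

\subsection{Smoothness away from the origin}

\begin{lem}\label{lem:away}
The symbol $K_0$ is smooth on $\T^d\setminus\{0\}$, and $|\partial^jK_0(\xi)|\lesssim|\xi|^{-j}$ for all $j$.
\end{lem}

\begin{proof}
We prove the following by induction on the integer $s\ge0$: for all $n,j,M$,
\begin{equation}\label{eq:away}
\big|\partial_\xi^j\,\Gamma^n_m(p_1+\xi,p_2-\xi,p_3,\ldots,p_n)\big|\lesssim\theta_j:=|\xi|^{-j}+m^{s-j}\qquad\text{if $\max_i|p_i|\le Mm$}.
\end{equation}
The lemma follows by taking $n=2$, $p=0$, $s=j$, and $m\downarrow0$.

By~\eqref{eq:unif}, the bound holds for $s=0$. It also holds for any $s$ in the range $m\ge c|\xi|$, where $c=c(d,n,M)>0$ is a small constant. Assume~\eqref{eq:away} for some $s$, and consider the right-hand side of~\eqref{eq:flow} for $m\le c|\xi|$. Since $|k|\le2m$, each $k_i$ is either $O(m)$ and independent of $\xi$, or of the form $\pm\xi+O(m)$. Each vertex that depends on $\xi$ has one argument $\xi+O(m)$, one argument $-\xi+O(m)$, and all others $O(m)$. By symmetry, the induction hypothesis applies to it, with a larger $M$. At the points $\pm\xi+O(m)$, we have $P_m=g\otimes\bar g/(\bar g\cdot K_mg)$. As $\theta_i\theta_j\lesssim\theta_{i+j}$ for $m\le|\xi|$, the chain rule and~\eqref{eq:ell} give $|\partial^jP_m|\lesssim\theta_j$ there. Leibniz' rule then gives $|\partial_\xi^j\dot\Gamma^n_m|\lesssim m^d\theta_j$.

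We integrate this bound from $m$ to $c|\xi|$ with $p$ fixed; the constraint on $p$ persists as the mass increases. Since
\[\int_m^{c|\xi|}\tau^d\big(|\xi|^{-j}+\tau^{s-j}\big)\frac{d\tau}\tau\lesssim|\xi|^{-j}+m^{s+1-j},\]
we obtain~\eqref{eq:away} for $s+1$.
\end{proof}

\subsection{Expansion at the origin}
Let $X$ be a Fr\'echet algebra of functions. We say that a family $(F_s)_{0<s\le1}$ has an \emph{expansion of order $M$} in $X$ if
\[F_s=\sum_{0\le j<M}s^j\pi_j(\log s)+O(s^{M-})\qquad\text{as $s\downarrow0$},\]
where the $\pi_j$ are polynomials with coefficients in $X$ and $\pi_0$ is constant. The expansion is \emph{complete} if this holds for all $M$. Such expansions are unique. They are preserved by products, and by inversion when $\pi_0$ is invertible.

\begin{prop}\label{prop:exp}
The functions $(\tau,q)\mapsto\Gamma^n_{s\tau}(sq)$ and $(\tau,q)\mapsto P_{s\tau}(sq)$ have complete expansions as $s\downarrow0$, uniformly for $\tau\in[0,1]$ and $q$ in compact sets. Here $P_0(0):=0$.
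\end{prop}

\begin{proof}
We follow the flow first from mass $1$ to mass $s$, and then from $s$ to $0$. Set $g_s(q):=g(sq)/s$, which is smooth in $(s,q)$ and equals $iq$ at $s=0$. For bounded $q$ and small $s$,
\begin{equation}\label{eq:resc}
P_{s\tau}(sq)=\frac{g_s\otimes\bar g_s}{b},\qquad Q_{s\tau}(sq)=\frac{\dot\rho_\tau\,g_s\otimes\bar g_s}{b^2},\qquad b:=\rho_\tau(q)+\bar g_s\cdot K_{s\tau}(sq)g_s.
\end{equation}

\step1 The functions $\gamma^n_s(q):=\Gamma^n_s(sq)$ have complete expansions in the space $C^\infty$, with its topology of locally uniform convergence of all derivatives.

\noindent
By~\eqref{eq:unif} and~\eqref{eq:impr}, $\gamma^n_s=D^n\sigma(u)+O(s)$ in $C^\infty$. Assume that all the $\gamma^n_s$ have expansions of order $M\ge1$. For $\tau=1$, the leading term of $b$ is $\chi(q)+q\cdot\bar\Aa q>0$. So the functions in~\eqref{eq:resc} have expansions of order $M$. After rescaling $k$ in~\eqref{eq:flow}, the same holds for $F_s(q):=s^{-d}\dot\Gamma^n_s(sq)$, which is also bounded in $C^\infty$ for $s\le1$ by~\eqref{eq:unif}. Now
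\[\gamma^n_s(q)=\Gamma^n_1(sq)-\int_s^1m^dF_m(sq/m)\,\frac{dm}m.\]
The first term is smooth in $s$. We show that the integral has an expansion of order $J:=M+d$, which closes the induction. We split $F_m$ into its Taylor polynomial of degree $J-1$ at $q=0$ and a remainder. Both have expansions of order $M$.

A monomial $c(m)q^\alpha$ of degree $i<J$ contributes $s^iq^\alpha\int_s^1m^{d-i}c(m)\frac{dm}m$. The explicit terms of $c$ integrate to powers and logarithms. Its error term $O(m^{M-})$ gives an integral that converges at $0$, hence a constant plus $O(s^{J-i-})$.

If $f$ vanishes to order $J$ at the origin, then $f(\cdot/t)=O(t^{-J})$ in $C^\infty$ for $t\ge1$, with constants controlled by seminorms of $f$. So the error term of the remainder contributes $\int_s^1O(m^{J-})(s/m)^J\frac{dm}m=O(s^{J-})$. An explicit term $m^j(\log m)^lf$ of the remainder, with $j<M$, contributes
\[s^{d+j}\int_1^{1/s}t^{d+j}(\log s+\log t)^lf(q/t)\,\frac{dt}t.\]
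As $d+j<J$, we may extend this integral to infinity at the cost of $O(s^{J-})$. The result is $s^{d+j}$ times a polynomial in $\log s$.

\step2 Conclusion.

\noindent
Let $X$ be the algebra of measurable functions of $(\tau,q)$ that are bounded for $\tau\in[0,1]$ and $q$ in compact sets. Again $\Gamma^n_{s\tau}(sq)=D^n\sigma(u)+O(s)$ in $X$. Assume that all these functions have expansions of order $M\ge1$ in $X$. We discard the point $(\tau,q)=(0,0)$ and divide $g_s\otimes\bar g_s$, $\dot\rho_\tau$ and $b$ by $\tau^2+|q|^2$. The quotients have expansions of order $M$ in $X$, because all $s$-derivatives of $g_s$ are $O(|q|)$. The leading term of the last quotient is bounded below. So the functions in~\eqref{eq:resc} have expansions of order $M$. We write
\[\Gamma^n_{s\tau}(sq)=\gamma^n_s(q)-s^d\int_\tau^1s^{-d}\dot\Gamma^n_{s\tau'}(sq)\,\frac{d\tau'}{\tau'}.\]
By~\eqref{eq:flow}, the integrand is an integral over $|k|\le2\tau'$ of products of functions with expansions of order $M$. The volume of that ball makes the $\tau'$-integral converge. With Step~1, we obtain an expansion of order $M+d$.
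\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
On a closed annulus around the origin, $F_s:=K_0(s\,\cdot)$ has a complete expansion $\sum_{j,l}s^j(\log s)^lc_{jl}$ in the sup norm, by Proposition~\ref{prop:exp}. It is bounded in every $C^i$ by Lemma~\ref{lem:away}.

We show that the $c_{jl}$ are smooth, taking $j$ in increasing order and, for each $j$, taking $l$ in decreasing order. Subtract from $F_s$ the terms that precede $c_{jl}$, divide by $s^j$, and apply $l$ times the operation $G_s\mapsto(G_s-G_{s/2})/\log2$. We obtain smooth functions $G_s$ such that $G_s=l!\,c_{jl}+O(s^{1-})$ in the sup norm, and $\|G_s\|_{C^i}=O(s^{-j-1})$ for every $i$. By interpolation, $G_s-G_{s/2}=O(s^{1/2})$ in every $C^i$. So $c_{jl}$ is smooth.

The remainder of order $M$ is now bounded in every $C^i$, and it is $O(s^{M-})$ in the sup norm. By interpolation, it is $O(s^{M-})$ in every $C^i$. Finally, the identity $F_s(tq)=F_{st}(q)$ and the uniqueness of expansions show that the term of order $j$ has the form $H_j(sq)$, with $H_j$ log-homogeneous of degree $j$. This is~\eqref{eq:exp}.
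\end{proof}

\begin{rem}\label{rem:Fourier}
We shall use the following standard fact. Let $S$ be a symbol that is smooth on $\T^d\setminus\{0\}$ and has an expansion of the form~\eqref{eq:exp}. Then its kernel is $\sum_{j<M}\check H_j(x)+O(|x|^{-d-M+})$. Here $\check H_j$ is the inverse Fourier transform on $\R^d$, which is log-homogeneous of degree $-d-j$ away from the origin. Indeed, the kernel of $S-\chi\sum_{j<M}H_j$ is $O(|x|^{-d-M+})$ by a dyadic decomposition and integration by parts, and the transform of $(1-\chi)H_j$ decays faster than any power.
\end{rem}

\subsection{Proof of Corollary~\ref{cor:main}}
Item~(a) follows from Theorem~\ref{th:main}(i), \eqref{eq:ell} and Plancherel's identity. For~(b), the symbol $P_0=g\otimes\bar g/(\bar g\cdot K_0g)$ has an expansion of the form~\eqref{eq:exp}, with leading term $\xi\otimes\xi/(\xi\cdot\bar\Aa\xi)$. By Theorem~\ref{th:main}(i), $H_j$ is a polynomial for $j<\nu$, so the terms of $P_0$ of degree less than $\nu$ are homogeneous. It remains to apply Remark~\ref{rem:Fourier}.

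For~(c), let $F$ be the periodization of $\e^{d/2}f(\e\,\cdot)$ on $\Lambda_N$, and take $m=\frac1N$. The $n$th cumulant of $(F,\nabla\phi)$ is $\partial_t^{n-1}(F,\nabla\psi_t)|_{t=0}$, where $\psi_t=D_h\Psi(0,t\nabla^*F)$. By~\eqref{eq:Leg},
\[R\psi_t+\nabla^*D\Gamma(\nabla\psi_t)=t\nabla^*F,\qquad\psi_0=0.\]
Differentiating this identity repeatedly, we find that the cumulant equals
\[N^{-d(n-1)}\sum_{p_1+\ldots+p_n=0}T_N^n(p)[\hat F(p_1),\ldots,\hat F(p_n)].\]
Here $T_N^n$ is a fixed polynomial in the entries of the vertex functions and of $P_{1/N}$, evaluated at partial sums of the $p_i$. We let $N\to\infty$, using Proposition~\ref{prop:unif}(ii) and the uniform moment bounds. For small $\e$, we then substitute $p=\e q$. The cumulant under $\mu_u$ becomes a constant times
\[\e^{(n-2)d/2}\int_{q_1+\ldots+q_n=0}T^n(\e q)[\hat f(q_1),\ldots,\hat f(q_n)]\,dq,\]
where $T^n$ is the same polynomial in the $\Gamma^{n'}_0$ and $P_0$. Proposition~\ref{prop:exp} with $\tau=0$ concludes the proof.\qed

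\section{The leading singularity}

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
Let $\theta\in C^\infty_c(\R^d\setminus\{0\})$, and let $\zeta$ be its inverse Fourier transform. For a bounded symbol $S$ on $\T^d$ with kernel $\check S$, set
\[\langle S\rangle_s:=\sum_{x\in\Z^d}\check S(x)\theta(sx)=\int_{\R^d}S(sq)\zeta(q)\,dq.\]
All moments of $\zeta$ vanish, so $|\langle S\rangle_s|\lesssim_\theta s^j\sup|\partial^jS|$ for all $j$. We shall prove that
\begin{equation}\label{eq:weak}
s^{-\nu}\langle K_0\rangle_s\to-\int\Sigma\,\theta\qquad\text{as $s\downarrow0$}.
\end{equation}
Since $\theta$ is arbitrary, comparison with the expansion of Remark~\ref{rem:Fourier} then shows that, away from the origin, $\check H_j=0$ for $j<\nu$ and $\check H_\nu=-\Sigma$. This is the assertion.

\step1 Reduction to a fixed rescaled mass.

\noindent
For $\tau>0$, let $\bar\Cc_\tau$ be the kernel on $\R^d$ of $\bar P_\tau(q):=q\otimes q/(\rho_\tau(q)+q\cdot\bar\Aa q)$, and let $\mathcal Q_\tau:=-\tau\partial_\tau\bar\Cc_\tau$ be that of $\bar Q_\tau:=-\tau\partial_\tau\bar P_\tau$. These matrices are symmetric and even. On the support of $\theta$, we have $\bar\Cc_\tau\to\bar\Cc$ as $\tau\downarrow0$, because the symbols differ by $O(\tau^d)$ in $L^1$. We also have $\bar\Cc_\tau=\tau^d\bar\Cc_1(\tau\,\cdot)\to0$ there as $\tau\uparrow\infty$, because $\bar P_1$ is a smooth symbol of order zero. For matrices $A^1,\ldots,A^\kappa$, write
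\[\{A^1,\ldots,A^\kappa\}_{ij}:=\partial_{ii_1\ldots i_\kappa}\sigma(u)\,\partial_{jj_1\ldots j_\kappa}\sigma(u)\,A^1_{i_1j_1}\cdots A^\kappa_{i_\kappa j_\kappa},\]
and set $\Sigma_\tau:=\frac1{\kappa!}\{\bar\Cc_\tau,\ldots,\bar\Cc_\tau\}$. As $K_1$ is smooth,
\[s^{-\nu}\langle K_0\rangle_s=o(1)-\int_0^{1/s}s^{-\nu}\langle\dot K_{s\tau}\rangle_s\,\frac{d\tau}\tau.\]
By~\eqref{eq:Kdot} with $j=\nu\pm1$, the integrand is $O(\min(\tau,\frac1\tau))$. By dominated convergence, \eqref{eq:weak} follows once we show that, for each fixed $\tau>0$,
\begin{equation}\label{eq:fixed}
s^{-\nu}\langle\dot K_{s\tau}\rangle_s\to-\tau\partial_\tau\int\Sigma_\tau\,\theta.
\end{equation}

\step2 Proof of~\eqref{eq:fixed}.

\noindent
We rescale the mass and all momenta in~\eqref{eq:flow} by $s$. The vertex functions converge pointwise and boundedly to the constant tensors $D^n\sigma(u)$, and $P,Q$ converge in the same way to $\bar P,\bar Q$. Terms whose limit does not depend on $q$ disappear after integration against $\zeta$. Convolutions of symbols become products of kernels.

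Let $\kappa=2$. In $s^{-d}\dot K_{s\tau}(sq)$, the term with $l=1$ has a constant limit. Each of the two terms with $l=2$ converges to the symbol of $\frac12\{\mathcal Q_\tau,\bar\Cc_\tau\}$. Their sum has kernel $-\tau\partial_\tau\Sigma_\tau$, as required.

Let $\kappa=3$. In~\eqref{eq:tad}, the rescaling of $k$ produces a factor $s^d$, and we insert
\[\Gamma^4_{s\tau}=\Gamma^4_1-\int_\tau^{1/s}\dot\Gamma^4_{s\tau'}\,\frac{d\tau'}{\tau'},\qquad\text{evaluated at $(sq,-sq,sk,-sk)$}.\]
After integration against $\zeta(q)$, the first term is $O(s^{d+1})$, and the integrand is $O(s^d/\tau')$ by~\eqref{eq:unif} with $j=d+1$. So we may pass to the limit at fixed $\tau'$, using~\eqref{eq:flow} with $n=4$. Only partitions into blocks of even size occur. Those that keep the indices $1$ and $2$ together have limits independent of $q$. There remain four ordered partitions into pairs, each with weight $\frac12$, and they contribute equally. The limit of $s^{-2d}\langle\dot K_{s\tau}\rangle_s$ is thus the integral of $\theta$ against
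\[\big(-\tfrac12\big)\cdot(-1)\cdot4\cdot\tfrac12\int_\tau^\infty\{\mathcal Q_\tau,\mathcal Q_{\tau'},\bar\Cc_{\tau'}\}\,\frac{d\tau'}{\tau'}=\tfrac12\{\mathcal Q_\tau,\bar\Cc_\tau,\bar\Cc_\tau\}=-\tau\partial_\tau\Sigma_\tau.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(iv)]
Up to degree $\nu+2$, the expansion of $\hat B=\bar g\cdot K_0g$ is a polynomial plus $\xi\cdot H_\nu(\xi)\xi$. Away from the origin, the kernel of this last term is $\partial_i\partial_j\Sigma_{ij}$. Remark~\ref{rem:Fourier} gives the asymptotics of $B$. If some factorization had a symbol of class $C^\nu$, then $\hat B$ would be a polynomial up to $o(|\xi|^{\nu+2})$, and $\partial_i\partial_j\Sigma_{ij}$ would vanish.

It remains to exclude that $\partial_i\partial_j\Sigma_{ij}\equiv0$ while $T(x):=D^{\kappa+1}\sigma(u)[x,\ldots,x]$ is not zero. After a linear change of variables, we may assume $\bar\Aa=\Id$. For $u=0$ this change is a dilation, since $\sigma$ is invariant under permutations and sign changes of the coordinates. We write $\propto$ for equality up to a nonzero constant. With $r=|x|$, $\omega=x/r$ and $\Pi=\Id-\omega\otimes\omega$,
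\[\bar\Cc\propto r^{-d-2}(r^2\Id-d\,x\otimes x)=r^{-d}\big(\Pi-(d-1)\omega\otimes\omega\big).\]
Thus $r^{\kappa(d+2)}\Sigma$ is a polynomial, congruent modulo $r^2$ to a nonzero multiple of $\partial T\otimes\partial T$. By Euler's identity, the polynomial $r^{\kappa(d+2)+4}\partial_i\partial_j\Sigma_{ij}$ is congruent modulo $r^2$ to a nonzero multiple of $T^2$. As $r^2$ is irreducible in $\R[x]$, it must divide $T$.

If $\kappa=2$, then $T=r^2\,v\cdot x$ for some $v\ne0$. For harmonic functions $h_1,h_2$, a direct computation gives
\[\partial_i\big(\partial_{ikl}\sigma(u)\,\partial_kh_1\partial_lh_2\big)\propto(v\cdot\partial)(\partial h_1\cdot\partial h_2).\]
We apply this twice to first derivatives of $\bar G$ and obtain
\[\partial_i\partial_j\Sigma_{ij}\propto(v\cdot\partial)^2|\partial^2\bar G|^2\propto(v\cdot\partial)^2r^{-2d}\not\equiv0.\]

If $\kappa=3$, the quadratic form $T/r^2$ has the symmetries of the cube, so $T\propto r^4$. Then
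\[\Sigma\propto\tr(\bar\Cc^2)\bar\Cc+2\bar\Cc^3\propto r^{-3d}(c_1\Pi-c_2\,\omega\otimes\omega),\]
with $c_1=d(d-1)+2$ and $c_2=d(d-1)^2+2(d-1)^3\ge(d-1)c_1$. The double divergence of the last expression is
\[-(2d+2)\big((2d+1)c_2-(d-1)c_1\big)r^{-3d-2}\ne0.\]
In both cases we have reached a contradiction.
\end{proof}

\begin{rem}\label{rem:ex}
Unless $\sigma$ is exactly quadratic, $D^3\sigma\ne0$ on a nonempty open set of tilts. For an explicit example, take the dipole gas potential $V(t)=\frac12t^2-z\cos t$ with $|z|\le\frac12$. By the Brascamp--Lieb inequality, $\partial_z^2\sigma_N$ is bounded uniformly. A Gaussian computation at $z=0$ then gives, uniformly in $u$,
\[\sigma(u)=\tfrac12|u|^2+z\,e^{-\frac1{2d}}\sum_i(1-\cos u_i)+O(z^2).\]
By~\eqref{eq:unifN}, the derivatives of order at least $2$ of the error are bounded uniformly in $z$, so they are $o(z)$ by interpolation. For small $z\ne0$, we thus have $D^4\sigma(0)\ne0$ and $D^3\sigma(\frac\pi2e_1)\neq0$. Both exponents in Theorem~\ref{th:main} are therefore optimal in every dimension.
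\end{rem}

\appendix
\section{Proof of Lemma~\ref{lem:Morrey}}\label{app}

We use the De Giorgi--Nash--Moser theorem for time-dependent conductances on $\Z^d$ (local boundedness and H\"older continuity; see~\cite{GOS,DD}), in the following form. There are $\alpha\in(0,1)$ and $C$, depending only on $d,\lambda$, such that every solution of $(\partial_t+\nabla^*\Aa\nabla)w=0$ in $U_r(z)$ satisfies
\begin{equation}\label{eq:Nash}
\operatorname*{osc}_{U_{\theta r}(z)}w\le C\theta^\alpha\inf_c\Big(\fint_{U_r(z)}|w-c|^2\Big)^\frac12\qquad\text{for $\tfrac1r\le\theta\le\tfrac18$}.
\end{equation}
Set $\beta:=1-\frac\alpha2$ and $L:=\frac1m$. We may assume that all functions are real and that $\|f\|+\|f'\|=1$. By covering, $[F]_{r'}\lesssim[F]_r$ for $r'\ge r\ge1$.

\step1 Estimate at scale $L$.

\noindent
For $0<\delta\le1$, the weight $\varpi(t,x)=(1+\delta^2m^4t^2+\delta^2m^2|x|^2)^{-d}$ satisfies
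\[|\partial_t\varpi|\lesssim\delta m^2\varpi,\qquad\Big|\frac{\varpi(t,x)}{\varpi(t,y)}-1\Big|\lesssim\delta m|x-y|(1+m|x-y|)^{2d}.\]
By~\eqref{eq:R} and Schur's test, conjugation by $\varpi^{\pm1}$ changes $\nabla$ by $O(\delta m)$ and $R$ by $O(\delta m^2)$ as operators on $\ell^2(\Z^d)$. We test the equation with $\varpi^2w$. Writing $\Ds=(\nabla,m)$ and using the coercivity in~\eqref{eq:R}, we get
\[\tfrac12\tfrac d{dt}\|\varpi w\|_{\ell^2}^2+(c-C\delta)\|\Ds(\varpi w)\|_{\ell^2}^2\lesssim\|\varpi(f,f')\|_{\ell^2}\|\Ds(\varpi w)\|_{\ell^2}.\]
We fix $\delta$ small and integrate from $t=-\infty$, which is allowed since $w$ is bounded. This gives $\sup_t\|\varpi w\|_{\ell^2}^2\lesssim L^{d+2-2\beta}$. The same holds for all translates of the weight, so
\begin{equation}\label{eq:top}
\sup_{t,x}\ L^{-d}\sum_{|y-x|_\infty\le L}|w(t,y)|^2\lesssim L^{2-2\beta}.
\end{equation}
By~\eqref{eq:R}, it follows that $\sup|Rw|\lesssim m^{1+\beta}$. Hence
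\[(\partial_t+\nabla^*\Aa\nabla)w=\nabla^*f+mf'',\qquad f'':=f'-m^{-1}Rw,\qquad\|f''\|\lesssim1.\]

\step2 Campanato iteration.

\noindent
Let $\Phi(r):=\sup_z\inf_c(\fint_{U_r(z)}|w-c|^2)^{1/2}$. Fix $8\le r\le L$ and $z=(t,x)$. Let $w_0$ solve the last equation on $(t-r^2,t]\times\Z^d$, with zero initial data and with $f,f''$ replaced by their restrictions to $U_{2r}(z)$. The energy estimate gives
\[\sup_{(t-r^2,t]}\|w_0\|_{\ell^2}^2\lesssim r^{d+2}\big([f]_{2r}^2+m^2r^2[f'']_{2r}^2\big)\lesssim r^{d+2-2\beta}.\]
Applying~\eqref{eq:Nash} to $w-w_0$, we deduce
\[\Phi(\theta r)\le C\theta^\alpha\Phi(r)+C\theta^{-d/2}r^{1-\beta}\qquad\text{for $\tfrac1r\le\theta\le\tfrac18$}.\]
Fix $\theta\le\frac18$ with $C\theta^{\alpha/2}\le\frac12$. For $r\ge\max(1,\theta L)$, \eqref{eq:top} gives $\Phi(r)\lesssim r^{1-\beta}$. Since $1-\beta=\frac\alpha2$, iteration extends this bound to all $r\ge1$. Caccioppoli's inequality then yields
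\[[\nabla w]_r\lesssim r^{-1}\Phi(4r)+[f]_{4r}+mr[f'']_{4r}\lesssim r^{-\beta}\qquad\text{for $1\le r\le L$}.\]
Comparing the averages of $w$ over dyadic cylinders and using~\eqref{eq:top}, we also get $[w]_1\lesssim L^{1-\beta}$. Finally, as $\nabla^*$ is a bounded operator, the equation gives $[\partial_tw]_1\lesssim1$. Therefore $\sup|\nabla w|\lesssim1$ and $\sup|w|\lesssim L^{1-\beta}$. Altogether, $\|\nabla w\|+m\|w\|\lesssim1$.\qed

\end{document}
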